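\documentclass[oneside]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{convention}[theorem]{Convention}
\newtheorem{procedure}[theorem]{Procedure}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\HH}{\mathbb{H}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\arcosh}{arcosh}

\title{Convex cocompact representations of small cancellation groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
    Let \(G\) be a group with a finite \(C'(1/400)\) presentation.
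    We show that every torsion-free finite index subgroup of \(G\) is isomorphic to a convex cocompact group of isometries of a real hyperbolic space of finite dimension.
    It follows that random groups at density less than \(1/800\) are convex cocompact Kleinian groups, and that torsion-free finitely presented \(C'(1/400)\) groups are CAT(\(-1\)), however much the lengths of their relators differ.
\end{abstract}

\maketitle

\section{Introduction}

A \emph{Kleinian group} is a discrete group of isometries of the real hyperbolic space \(\HH^N\), for some finite \(N\).
It is \emph{convex cocompact} if it acts cocompactly on a nonempty closed convex subset of \(\HH^N\).
Convex cocompact Kleinian groups and small cancellation groups are the two classical families of examples behind Gromov's definition of a hyperbolic group.
Not every hyperbolic group belongs to the first family, since an infinite group with property (T) is never Kleinian.
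Which ones do is a basic problem about Kleinian groups in higher dimensions, and it is poorly understood even for groups with one-dimensional boundary; see the survey \cite{KapSurvey}.

Small cancellation groups are the natural test case, as they include generic finitely presented groups.
Finitely presented \(C'(1/6)\) groups are cubulated \cite{Wise}, hence virtually special and linear \cite{Agol}.
Douba, Fl\'echelles, Weisman, and Zhu \cite{DFWZ} showed that cubulated hyperbolic groups have Anosov representations, which are the higher rank analogue of convex cocompact representations.
In rank one much less is known.
Apart from constructions using reflection groups and buildings, such as \cite{Bourdon,DLMR}, the closest result is the following theorem of Kapovich.

\begin{theorem}[\cite{KapPolygons}]
\label{thm:kapovich}
    The fundamental group of an acute negatively curved \(n\)-gon of finite groups, with \(n \geq 6\) even, is isomorphic to a convex cocompact Kleinian group.
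\end{theorem}

Desgroseilliers and Haglund \cite{DH} extended this to a wider class of groups acting on even-gonal complexes.
In these constructions two cells share at most an edge, and each cell is realised as a planar polygon.
A typical small cancellation presentation cannot be treated in this way, because its relators are covered by long overlapping pieces, and two planar polygons that share a corner lie in the same plane.
To our knowledge it has remained open whether any condition \(C'(\lambda)\) forces a finitely presented group to be virtually Kleinian, and whether a random group of small positive density is Kleinian.
The purpose of this paper is to answer both questions.

\begin{theorem}
\label{thm:main}
    Let \(G\) be a group with a finite \(C'(1/400)\) presentation.
    Then \(G\) has a finite index subgroup isomorphic to a convex cocompact Kleinian group.
    If \(G\) is torsion-free, then \(G\) itself is isomorphic to a convex cocompact Kleinian group.
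\end{theorem}

This follows from a more precise statement, in which the generators may be made as short as we please.

\begin{theorem}
\label{thm:main_better}
    Let \(G\) be a group with a finite \(C'(1/400)\) presentation and let \(X\) be the associated Cayley graph.
    Let \(\Gamma \leqslant G\) be a torsion-free subgroup of finite index, and let \(\eta > 0\).

    Then there are an integer \(N\), a representation \(\rho \colon \Gamma \to \Isom(\HH^N)\), and a \(\rho\)-equivariant quasi-isometric embedding \(\phi \colon X \to \HH^N\) that sends each edge to a path of length at most \(\eta\).
    In particular, \(\rho\) is faithful and its image is convex cocompact.
\end{theorem}

Our first application is to Gromov's density model \cite{Gromov,Ollivier}.

\begin{corollary}
\label{cor:random}
    With overwhelming probability, a random group at density \(d < 1/800\) is isomorphic to a convex cocompact Kleinian group.
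\end{corollary}

When \(d > 0\), the dimension of the hyperbolic space must tend to infinity with the length of the relators, by a theorem of Kozma and Lubotzky \cite{KL}.

Brown \cite{Brown} proved that a finitely presented group is CAT(\(-1\)) if it satisfies the \emph{uniform} \(C'(1/6)\) condition, in which every piece is compared with the shortest relator.
At the cost of a smaller constant, we can dispense with uniformity.

\begin{corollary}
\label{cor:cat}
    A torsion-free group with a finite \(C'(1/400)\) presentation acts properly and cocompactly on a proper CAT(\(-1\)) space.
\end{corollary}

\begin{remark}
    We have not optimised the constant \(1/400\), but our argument does not reach \(1/6\).
    Nor do we decide whether every cubulated hyperbolic group is virtually Kleinian.
\end{remark}

Our strategy resembles one used in the study of virtual joins by Mineh \cite{Mineh}, which builds on work of Minasyan and Mineh \cite{MinMin}.
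There, separability is used to pass to finite index subgroups so deep that a path can only backtrack in a controlled way, along a single coset at a time.
Each instance of backtracking is then treated as one step, and the resulting path is shown to be quasigeodesic.
Here, relators play a role similar to that of cosets.
Each wall of \(X\) is given its own direction in hyperbolic space, and a path backtracks when it crosses a wall more than once.
Treating each long stretch of a relator as one step, we show that geodesics make definite progress.
Separability of wall stabilisers lets us reuse directions without creating any new backtracking at short range, so that finitely many directions suffice.

Several ingredients have precedents.
Walls in small cancellation complexes are due to Wise \cite{Wise}, and our count of them along geodesics is in the spirit of \cite{Wise,AO}.
Sending the edges of a tree in mutually orthogonal directions is the construction of \cite{BIM}, and separability is used to obtain a finite dimensional representation in \cite{KapPolygons,DH}.
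What is new is the way the relators are closed up.
We find an exact relation between three arbitrarily short translations which survives when each translation is replaced by a string of orthogonal ones, and we design the walls so that every relator spells this relation.

Section~\ref{sec:prelim} fixes notation and states the results that we quote.
The relation is proved in Section~\ref{sec:relation}, and the walls are built from it in Section~\ref{sec:walls}.
In Section~\ref{sec:backtracking} we study backtracking along geodesics.
Section~\ref{sec:finite} constructs the representations, and Section~\ref{sec:end} completes the proofs.

\section{Preliminaries}
\label{sec:prelim}

\subsection{Notation and terminology}

The length of a path \(p\) is denoted \(\ell(p)\), its endpoints \(p_-\) and \(p_+\), and its inverse \(p^{-1}\).
A subgraph of a metric graph is \emph{convex} if it contains every geodesic between two of its vertices.

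Given a finite dimensional Euclidean space \(E\), extend its inner product to \(\RR o \oplus E\) by declaring that \(\langle o,o \rangle = -1\) and that \(o\) is orthogonal to \(E\).
We write \(\HH(E)\) for the sheet of the hyperboloid \(\langle v,v \rangle = -1\) containing \(o\), with the metric given by \(\cosh d(v,w) = -\langle v,w \rangle\).
For \(v \in E\), let \(K(v)\) be the linear map with
\[
    K(v)o = v \quad \textrm{and} \quad K(v)w = \langle v,w \rangle o \quad \textrm{for } w \in E,
\]
and let \(B(v) = \exp K(v)\).
If \(n \in E\) is a unit vector, then \(B(tn)\) is the translation with
\begin{equation}
\label{eq:boost}
    B(tn)o = (\cosh t)o + (\sinh t)n, \qquad B(tn)n = (\sinh t)o + (\cosh t)n,
\end{equation}
which fixes every vector orthogonal to \(o\) and \(n\).
An orthogonal transformation \(O\) of \(E\) acts on \(\HH(E)\) fixing \(o\), and \(OB(v)O^{-1} = B(Ov)\).

We will use the standard fact that if a finitely generated group acts on \(\HH(E)\) and its orbit maps are quasi-isometric embeddings, then the action has finite kernel and its image is discrete and convex cocompact.
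A path \(p\) is \emph{\((A,c)\)-quasigeodesic} if \(\ell(q) \leq A\,d(q_-,q_+) + c\) for each of its subpaths \(q\).
The spaces \(\HH(E)\) have a common hyperbolicity constant, so the constants in the next lemma do not depend on \(E\).

\begin{lemma}[{\cite[Chapitre 3, Th\'eor\`eme 1.4]{CDP}}]
\label{lem:local_global}
    For any \(A \geq 1\) and \(c \geq 0\) there are constants \(R_0, A'\), and \(c'\) with the following property.
    If every subpath of length at most \(R_0\) of a path \(p\) in \(\HH(E)\) is \((A,c)\)-quasigeodesic, then \(p\) is \((A',c')\)-quasigeodesic.
\end{lemma}

\subsection{Small cancellation groups}

Consider a finite presentation whose relators are cyclically reduced, and close the set of relators under inversion and cyclic permutation.
A \emph{piece} is a common prefix of two distinct relators.
The presentation satisfies \(C'(\lambda)\) if each piece occurring in a relator \(r\) is shorter than \(\lambda\) times the length of \(r\).
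By a \emph{polygon} we mean the image in the Cayley graph of a closed path labelled by a relator.
Attaching a disc along each polygon gives a simply connected complex.

\begin{lemma}[see {\cite[Chapter V]{LS}} and \cite{Wise}]
\label{lem:sc}
    Let \(X\) be the Cayley graph of a \(C'(\lambda)\) presentation, where \(\lambda \leq 1/6\).
    \begin{enumerate}[label=(\roman*)]
        \item Each polygon is an embedded cycle. If distinct polygons \(f\) and \(f'\) meet, then \(f \cap f'\) is a path, possibly trivial, of length less than \(\lambda \min\{\ell(f),\ell(f')\}\).
        \item Each embedded cycle in \(X\) contains a subpath of some polygon \(f\) of length greater than \((1-3\lambda)\ell(f)\).
    \end{enumerate}
\end{lemma}

Part (ii) is Greendlinger's lemma.
Neither statement is affected by rescaling \(X\) or subdividing its edges.

\subsection{Profinite topology}

A subgroup \(H\) of a group \(\Gamma\) is \emph{separable} if it is closed in the profinite topology.
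Equivalently, for each \(g \in \Gamma \setminus H\) there is a finite index normal subgroup \(\Gamma' \lhd \Gamma\) with \(g \notin \Gamma' H\).

\begin{theorem}[\cite{Wise,HW,Agol}]
\label{thm:qcerf}
    A group with a finite \(C'(1/6)\) presentation is hyperbolic and virtually torsion-free, and all of its quasiconvex subgroups are separable.
\end{theorem}

\section{A relation between short translations}
\label{sec:relation}

If \(v_1, \dots, v_k\) are the steps of a small closed path in \(E\), then \(B(v_1) \cdots B(v_k)\) is, to leading order, a rotation determined by the signed areas that the path encloses.
We therefore need a closed path whose signed areas all vanish.
We will also need it to be embedded, which is impossible in the plane.

\begin{definition}
\label{def:loop}
    Let \(P(x,y,z) = (-y,x,-z)\), and let \(\Lambda_0\) be the path in the cubic lattice with consecutive vertices
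    \begin{gather*}
        (-1,-1,-1),\ (-1,-1,-2),\ (0,-1,-2),\ (0,-1,-1),\ (1,-1,-1),\\
        (1,-1,0),\ (2,-1,0),\ (2,-1,1),\ (2,-2,1),\\
        (2,-2,0),\ (1,-2,0),\ (1,-2,1),\ (1,-1,1).
    \end{gather*}
    The last of these is the image of the first under \(P\).
    We write \(\Lambda\) for the closed path obtained by concatenating \(\Lambda_0, P\Lambda_0, P^2\Lambda_0\), and \(P^3\Lambda_0\).
\end{definition}

\begin{remark}
\label{rem:loop}
    The path \(\Lambda\) has \(48\) steps.
    The odd steps are parallel to the \(z\)-axis, and twelve of the even steps are parallel to each of the other axes.
    The projection of \(\Lambda\) to the \(xy\)-plane runs anticlockwise around \([-1,1]^2\), and at each corner it makes a clockwise circuit of a unit square, such as \([1,2] \times [-2,-1]\).
    Only these four corners are visited twice.
    Above \((1,-1)\) the two visits occupy the heights \([-1,0]\) and \([1,2]\), so by symmetry \(\Lambda\) is embedded.
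\end{remark}

For \(\alpha, \beta > 0\), let \(\Lambda(\alpha,\beta)\) be the image of \(\Lambda\) under \((x,y,z) \mapsto (\alpha x, \alpha y, \beta z)\).
Denote its steps by \(v_1, \dots, v_{48}\), and set
\[
    w(\alpha,\beta) = B(v_1) \cdots B(v_{48}) \in \Isom(\HH(\RR^3)).
\]

\begin{proposition}
\label{prop:relation}
    There is a constant \(u_0 > 0\) such that for each \(u \in (0,u_0]\) there is \(\sigma \in [3/10,1/2]\) for which the numbers \(\alpha, \beta > 0\) given by
    \[
        \log\cosh \alpha = (1-\sigma)u \quad \textrm{and} \quad \log\cosh \beta = \sigma u
    \]
    satisfy \(w(\alpha,\beta) = 1\).
\end{proposition}

\begin{proof}
    Let \(v_0\) be the initial vertex of \(\Lambda(\alpha,\beta)\), let \(n_x, n_y, n_z\) be the standard basis of \(\RR^3\), and write
    \[
        g = B(v_0)\, w(\alpha,\beta)\, B(-v_0), \qquad \mu = \langle n_x, g n_y \rangle - \langle n_y, g n_x \rangle.
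    \]
    We first show that when \(\alpha\) and \(\beta\) are small, the single equation \(\mu = 0\) implies \(g = 1\).

    Since \(v_{i+12} = Pv_i\) and \(P^4 = 1\), we have \(g = M^4\), where
    \[
        M = B(v_0) B(v_1) \cdots B(v_{12}) P B(-v_0)
    \]
    is close to \(P\).
    The eigenvalues of \(P\) on \(\RR o \oplus \RR^3\) are \(1,-1,i,-i\), and the spectrum of \(M\) is invariant under inversion and complex conjugation.
    Hence \(M\) has eigenvalues \(1, -1, e^{\pm i\theta}\) with \(\theta\) close to \(\pi/2\), and the last two belong to a plane \(\Pi\) close to the \(xy\)-plane.
    Thus \(g\) rotates \(\Pi\) through \(4\theta\) and fixes \(\Pi^\perp\) pointwise.
    If \(J_\Pi\) denotes orthogonal projection to \(\Pi\) followed by a quarter turn, then
    \[
        \mu = \langle n_x, (g - g^{-1}) n_y \rangle = 2 \sin(4\theta) \langle n_x, J_\Pi n_y \rangle.
    \]
    The last factor is close to \(\pm 1\).
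    So \(\mu = 0\) forces \(\theta = \pi/2\), and then \(g = 1\).

    We now estimate \(\mu\).
    Let \(c = (x,y,z) \colon [0,1] \to \RR^3\) be the closed path that runs straight from the origin to \(v_0\), around \(\Lambda(\alpha,\beta)\), and straight back.
    Multiplying out the exponential series gives the usual expansion in iterated integrals (compare \cite{HL}),
    \[
        g = \sum_{k \geq 0} \int_{t_1 < \dots < t_k} K(dc(t_1)) \cdots K(dc(t_k)),
    \]
    whose \(k\)th term has norm at most \(\ell(c)^k/k!\).
    The odd terms interchange \(\RR o\) and \(\RR^3\), so they do not contribute to \(\mu\).
    The signed area of a closed planar path \((U,V)\) is
    \[
        \Area(U,V) = \tfrac{1}{2} \int_{s<t} \big( dU(s)\,dV(t) - dV(s)\,dU(t) \big) = \oint U\,dV.
    \]
    The term with \(k = 2\) contributes \(2\Area(x,y)\) to \(\mu\), and this vanishes by Remark~\ref{rem:loop}.

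    The term with \(k = 4\) contributes to \(\langle n_x, g n_y \rangle\) the integral of
    \(dx(t_1) \langle dc(t_2), dc(t_3) \rangle dy(t_4)\).
    Integrating out \(t_1\) and \(t_4\), and using \(c(0) = c(1) = 0\), we find that its contribution to \(\mu\) is
    \[
        -\int_{s<t} \big( x(s)y(t) - y(s)x(t) \big) \langle dc(s), dc(t) \rangle = -2 \sum_{\xi \in \{x,y,z\}} \Area(c_\xi),
    \]
    where \(c_\xi(t) = \big( \int_0^t x\,d\xi, \int_0^t y\,d\xi \big)\).
    The part of \(c_\xi\) corresponding to \(\Lambda(\alpha,\beta)\) is closed: for \(\xi = x, y\) because \(\Area(x,y) = 0\), and for \(\xi = z\) by the computation below.
    The two remaining parts are inverse to each other and can be ignored.

    Let \(\operatorname{wind}\) be the winding number function of \((x,y)\).
    By Green's theorem,
    \begin{align*}
        \Area(c_x) + \Area(c_y) &= \tfrac{1}{2} \oint (x^2 y\,dx - xy^2\,dy) = -\tfrac{1}{2} \iint (x^2+y^2) \operatorname{wind} \\
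        &= -\tfrac{1}{2} \Big( \tfrac{8}{3} - 4 \cdot \tfrac{14}{3} \Big) \alpha^4 = 8\alpha^4.
    \end{align*}
    The path \(c_z\) moves only during the vertical steps.
    After division by \(\alpha\beta\), its increments along \(\Lambda_0\) are
    \[
        q_1, \dots, q_6 = (1,1),\ (0,-1),\ (1,-1),\ (2,-1),\ (-2,2),\ (1,-2).
    \]
    Their sum is \((3,-2)\), and \(\sum_{i<j} \det(q_i,q_j) = -1-1+0+4-4 = -2\).
    The increments along each later quarter of \(\Lambda\) are those of the previous quarter, turned clockwise through a right angle.
    The four sums therefore form a closed clockwise square of area \(13\), and
    \[
        \Area(c_z) = \big( {-13} + 4 \cdot \tfrac{1}{2} \cdot (-2) \big) \alpha^2\beta^2 = -17\alpha^2\beta^2.
    \]

    We have shown that \(\mu = -2\alpha^2(8\alpha^2 - 17\beta^2) + O((\alpha+\beta)^6)\).
    For \(\alpha\) and \(\beta\) as in the statement, \(\alpha^2 = 2(1-\sigma)u + O(u^2)\) and \(\beta^2 = 2\sigma u + O(u^2)\), so
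    \[
        \mu = -8(1-\sigma)(8-25\sigma)u^2 + O(u^3),
    \]
    uniformly in \(\sigma \in [3/10,1/2]\).
    For small \(u\) this is negative at \(\sigma = 3/10\) and positive at \(\sigma = 1/2\).
    The intermediate value theorem gives \(\sigma\) with \(\mu = 0\), and then \(w(\alpha,\beta) = 1\).
\end{proof}

\section{Wires and walls}
\label{sec:walls}

\begin{convention}
\label{conv}
    From now on \(\lambda = 1/400\), and \(G, X, \Gamma\), and \(\eta\) are as in Theorem~\ref{thm:main_better}.
    We give each edge of \(X\) length \(48\) and cut it into \emph{unit edges}.
    Being torsion-free, \(\Gamma\) acts freely on the set of polygons, and we let \(m\) be the number of orbits.
    Let \(L \geq 48\) be an upper bound for the lengths of the polygons.
    We fix \(\varepsilon > 0\) with
    \begin{equation}
    \label{eq:epsilon}
        \varepsilon L \leq u_0 \quad \textrm{and} \quad L(2m+1) \arcosh(e^\varepsilon) \leq \min\{\eta, 1/100\},
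    \end{equation}
    where \(u_0\) is the constant of Proposition~\ref{prop:relation}.
\end{convention}

\subsection{Wires}

We begin by marking the pattern of \(\Lambda\) on each polygon.

\begin{procedure}
\label{proc}
    Make the choices below for one polygon \(f\) in each \(\Gamma\)-orbit, and extend them equivariantly.
    \begin{enumerate}[label=\textbf{Step \arabic*.}, leftmargin=*]
        \item
            Parametrise \(f\) by \(\RR/\ell(f)\ZZ\), with the ends of unit edges at the integers.
            Let \(\sigma_f\) be given by Proposition~\ref{prop:relation} for \(u = \varepsilon\ell(f)/24\).
            For \(k = 1, \dots, 48\), the \(k\)th \emph{side} of \(f\) is the arc centred at the integer \(k\ell(f)/48\), of length \(\sigma_f \ell(f)/24\) if \(k\) is odd and \((1-\sigma_f)\ell(f)/24\) if \(k\) is even.
            The sides tile \(f\).
            The \(k\)th side has a \emph{type} in \(\{x,y,z\}\) and a \emph{sign} in \(\{\pm 1\}\), namely the axis and the direction of the \(k\)th step of \(\Lambda\).
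        \item
            Subdivide every unit edge of \(X\) at the points whose distance from one of its ends is congruent modulo \(1\) to \(\sigma_{f'}\ell(f')/48\), for some polygon \(f'\).
            This cuts each unit edge into at most \(2m+1\) parts, and the word \emph{edge} will henceforth refer to these parts.
            Each side is a union of edges.
            The vertex set of \(f\) is invariant under the maps \(t \mapsto \pm t + k\) with \(k \in \ZZ\), so both isometries between two sides of \(f\) of the same type send edges to edges.
        \item
            For each type, list the sides of that type in order as \(s_1, \dots, s_{2k}\).
            Identify \(s_j\) with \(s_1\) by the isometry that preserves the direction of \(f\) if \(j\) is odd, and reverses it if \(j\) is even.
            A \emph{wire} of \(f\) consists of an edge of \(s_1\) and the edges of \(s_2, \dots, s_{2k}\) identified with it.
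            We orient an edge of a wire along \(f\) if its side has sign \(+1\), and against \(f\) otherwise.
    \end{enumerate}
\end{procedure}

The wires of \(f\) partition its edges.
A wire has \(12\) or \(24\) edges, all of the same length, which we call the \emph{length} of the wire.
Each side \(s\) of \(f\) satisfies
\begin{equation}
\label{eq:sides}
    5\lambda\ell(f) = \ell(f)/80 \leq \ell(s) \leq \ell(f)/24.
\end{equation}
Consecutive sides have different types, so distinct edges of a wire of \(f\) are at distance at least \(5\lambda\ell(f)\) along \(f\).

For each edge \(e\), define \(t_e > 0\) by
\[
    \log\cosh t_e = \varepsilon\ell(e).
\]
By \eqref{eq:epsilon}, the sum of the numbers \(t_e\) over a polygon, or over an original edge of the Cayley graph, is at most \(\min\{\eta,1/100\}\).

\begin{lemma}
\label{lem:flat}
    Let \(f = e_1 \dots e_r\) be a polygon, traversed in its chosen direction from the start of its first side.
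    Suppose that the wires \(\omega\) of \(f\) are assigned orthonormal vectors \(n_\omega\) in a Euclidean space \(E\).
    If \(e_i\) belongs to \(\omega\), let \(n_i = \pm n_\omega\), according to whether or not \(e_i\) agrees with the orientation of \(\omega\).
    Then
    \[
        B(t_{e_1}n_1) \cdots B(t_{e_r}n_r) = 1.
    \]
\end{lemma}

\begin{proof}
    Let \(\alpha\) and \(\beta\) be the numbers from Proposition~\ref{prop:relation} associated to \(f\) in Step~1.
    Fix a type \(\xi\), and let \(\omega_1, \dots, \omega_l\) be the wires of that type, in the order in which they meet the first side of type \(\xi\).
    Write \(E_\xi\) for the span of their vectors.
    Let \(B_i = B(t_e n_{\omega_i})\), where \(e\) is any edge of \(\omega_i\), and let \(T = B_1 \cdots B_l\).

    As the vectors \(n_{\omega_i}\) are orthonormal, \eqref{eq:boost} shows that \(-\langle To,o \rangle\) is the product of the numbers \(\cosh t_e\) over a side of type \(\xi\).
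    This is \(\cosh\alpha\) for \(\xi = x,y\) and \(\cosh\beta\) for \(\xi = z\).
    Hence \(To = B(v_\xi)o\) for some \(v_\xi \in E_\xi\) of norm \(\alpha\) or \(\beta\) respectively.
    It follows that \(T = B(v_\xi)O_\xi\), where \(O_\xi\) is an orthogonal transformation of \(E_\xi\), extended by the identity.

    Let \(J\) act as \(-1\) on \(E_\xi\) and trivially on its orthogonal complement.
    Conjugation by \(J\) inverts \(B(v_\xi)\) and each \(B_i\), and fixes \(O_\xi\).
    So if the \(j\)th side of type \(\xi\) has sign \(\delta\), then its contribution to the product is
    \[
        B_1^\delta \cdots B_l^\delta = B(\delta v_\xi) O_\xi \quad \textrm{or} \quad B_l^\delta \cdots B_1^\delta = O_\xi^{-1} B(\delta v_\xi),
    \]
    according to whether \(j\) is odd or even.
    Now \(O_\xi\) commutes with every factor of another type, and the number of sides of type \(\xi\) is even.
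    The factors \(O_\xi^{\pm 1}\) therefore cancel in pairs.
    Since \(v_x, v_y\), and \(v_z\) are orthogonal, what remains is a copy of \(w(\alpha,\beta)\), which is trivial.
\end{proof}

The \emph{signed count} of a wire along a path is the number of its edges that the path traverses positively, minus the number that it traverses negatively.
The next lemma is the reason for requiring \(\Lambda\) to be embedded.

\begin{lemma}
\label{lem:count}
    Let \(q\) be an edge path in a polygon \(f\), with no repeated edges and with \(3\lambda\ell(f) < \ell(q) \leq \ell(f)/2\).
    Then the wires of \(f\) with nonzero signed count along \(q\) have total length greater than \(3\lambda\ell(f)\).
\end{lemma}

\begin{proof}
    If \(q\) lies in the union of two consecutive sides, then its edges belong to distinct wires and we are done.
    Suppose otherwise, and let \(s\) and \(s'\) be the sides containing the first and last edges of \(q\).
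    These sides are disjoint, by \eqref{eq:sides} and the upper bound on \(\ell(q)\).

    Choose any three wires of \(f\), one of each type.
    Their signed counts along \(q\) form a vector in \(\ZZ^3\), which is the difference between an endpoint of the step of \(\Lambda\) corresponding to \(s'\) and an endpoint of the step corresponding to \(s\).
    This vector is nonzero, as \(\Lambda\) is embedded.
    Since the three wires were arbitrary, there is a type all of whose wires have nonzero signed count.
    Their total length is that of a side, so \eqref{eq:sides} gives the result.
\end{proof}

\subsection{Galleries and walls}

\begin{definition}[Gallery]
    A \emph{gallery} is a sequence \(e_0, f_1, e_1, \dots, f_n, e_n\), with \(n \geq 1\), in which the \(f_i\) are polygons with \(f_i \neq f_{i+1}\), and \(e_{i-1}\) and \(e_i\) are edges of \(f_i\) at distance at least \(5\lambda\ell(f_i)\) along \(f_i\).
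\end{definition}

\begin{lemma}
\label{lem:gallery}
    Let \(e_0, f_1, \dots, f_n, e_n\) be a gallery.
    \begin{enumerate}[label=(\roman*)]
        \item If \(|i-j| \geq 2\), then \(f_i\) and \(f_j\) are disjoint.
        \item The subgraph \(Y = f_1 \cup \dots \cup f_n\) is convex. In particular, polygons are convex.
        \item A geodesic containing \(e_0\) and \(e_n\) meets each \(f_i \cap f_{i+1}\), and meets each \(f_i\) in a path of length greater than \(3\lambda\ell(f_i)\).
    \end{enumerate}
\end{lemma}

\begin{proof}
    Write \(q_0 = e_0\), \(q_n = e_n\), and \(q_i = f_i \cap f_{i+1}\) for \(0 < i < n\).
    By Lemma~\ref{lem:sc}(i), the distance from \(q_{i-1}\) to \(q_i\) along \(f_i\) is greater than \(3\lambda\ell(f_i)\).
    The same lemma then shows that
    \begin{equation}
    \label{eq:no_bridge}
        \textrm{no polygon other than } f_i \textrm{ meets both } q_{i-1} \textrm{ and } q_i.
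    \end{equation}

    We prove (i) and (ii) together by induction on \(n\).
    For (i) we may assume that \(n \geq 3\).
    Both \(f_n\) and \(f_1 \cup \dots \cup f_{n-1}\) are convex by induction, so their intersection is connected.
    It contains \(q_{n-1}\).
    If it also met \(f_1 \cup \dots \cup f_{n-2}\), then it would meet \((f_1 \cup \dots \cup f_{n-2}) \cap f_{n-1} = q_{n-2}\), contrary to \eqref{eq:no_bridge}.
    This proves (i).

    It follows that a path in \(Y\) from \(f_j\) to \(f_k\) meets \(q_i\) whenever \(j \leq i < k\).
    So if \(f\) is a polygon other than \(f_1, \dots, f_n\), then by \eqref{eq:no_bridge} any embedded path in \(f \cap Y\) lies in the union of at most two of the \(f_i\).
    Such a path has length less than \(2\lambda\ell(f)\).

    Suppose that (ii) fails.
    Then there is a nontrivial geodesic \(p\) that meets \(Y\) exactly in its endpoints.
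    Let \(r\) be a shortest path in \(Y\) between these endpoints.
    By Lemma~\ref{lem:sc}(ii), the cycle \(p \cup r\) contains a subpath \(s\) of a polygon \(f\) with \(\ell(s) > (1-3\lambda)\ell(f)\).
    If \(f\) were one of the \(f_i\), then \(s\) would lie in \(r\), and \(r\) could be shortened in \(Y\).
    Hence the previous paragraph applies to \(f\).
    If \(s\) contains \(r\), then \(\ell(s) \leq \ell(p) + \ell(r) \leq 2\ell(r) < 4\lambda\ell(f)\).
    If not, then \(s\) consists of at most one subpath of the geodesic \(p\) and at most two subpaths of \(r\), so \(\ell(s) < (1/2 + 4\lambda)\ell(f)\).
    Both bounds contradict the choice of \(s\).

    Finally, the part of a geodesic between \(e_0\) and \(e_n\) lies in \(Y\), so it meets every \(q_i\).
    The intersection of the geodesic with \(f_i\) is connected by convexity, and (iii) follows.
\end{proof}

\begin{definition}[Wall]
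    Consider the equivalence relation on oriented edges generated by declaring the positively oriented edges of each wire to be equivalent, and likewise their inverses.
    Its classes are called \emph{oriented walls}, and the underlying sets of unoriented edges are called \emph{walls}.
\end{definition}

Let \(\mathcal{I}\) be the bipartite graph whose vertices are the unoriented edges and the wires, in which each wire is joined to the edges that it contains.
The walls correspond to the components of \(\mathcal{I}\).
A reduced path \(e_0, \omega_1, e_1, \dots, \omega_n, e_n\) in \(\mathcal{I}\) gives a gallery when each wire is replaced by its polygon.
Indeed, consecutive polygons differ because the wires of one polygon have no common edge, and the distance condition was noted after \eqref{eq:sides}.

\begin{lemma}
\label{lem:walls}
    Distinct wires of a polygon lie in distinct walls, and no oriented edge is equivalent to its inverse.
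    Moreover, the stabiliser in \(\Gamma\) of an oriented wall is separable in \(\Gamma\).
\end{lemma}

\begin{proof}
    A nontrivial reduced path in \(\mathcal{I}\) that starts and ends at wires can be extended at both ends, and so gives a gallery.
    The polygons of a gallery are pairwise distinct by Lemma~\ref{lem:gallery}(i).
    Hence no such path joins two wires of the same polygon, or a wire to itself.
    This proves the first claim, and shows that \(\mathcal{I}\) is a forest.
    An orientation of one edge therefore propagates consistently over its wall, which is the second claim.

    Let \(H\) be the stabiliser of an oriented wall \(W\).
    An element of \(\Gamma\) that sends some oriented edge of \(W\) into \(W\) lies in \(H\), so \(H\) has finitely many orbits on \(W\).
    By Lemma~\ref{lem:gallery}(ii), a geodesic between endpoints of edges of \(W\) stays within distance \(L\) of \(W\).
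    Thus \(H\) is quasiconvex, and Theorem~\ref{thm:qcerf} shows that it is separable in \(G\), hence in \(\Gamma\).
\end{proof}

\section{Backtracking along geodesics}
\label{sec:backtracking}

A geodesic may cross a wall many times, and at places that are far apart.
In this section we find many walls for which this backtracking is confined to one polygon and does not cancel out.

\begin{definition}[Isolated wall]
    A wall \(W\) is \emph{isolated} for a geodesic edge path \(p\) if either
    \begin{enumerate}[label=(\roman*)]
        \item exactly one edge of \(p\) lies in \(W\), or
        \item the edges of \(p\) that lie in \(W\) all belong to one wire contained in \(W\), and this wire has nonzero signed count along \(p\).
    \end{enumerate}
\end{definition}

\begin{proposition}
\label{prop:isolated}
    A geodesic edge path \(p\) has at least \(\ell(p)/L\) isolated walls.
\end{proposition}

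\begin{proof}
    Call the path \(p \cap f\) the \emph{run} of a polygon \(f\) if its length is greater than \(3\lambda\ell(f)\).
    We will associate an isolated wall to each run, and to each edge of \(p\) that lies in no run.

    Suppose that an edge \(e\) of \(p\) lies in the same wall as another edge of \(p\).
    The two are joined by a gallery, so \(e\) lies in a run by Lemma~\ref{lem:gallery}(iii).
    Hence an edge that lies in no run is the only edge of \(p\) in its wall, and this wall is isolated.

    Now let \(f\) be a polygon with a run, and call \(f' \neq f\) a \emph{neighbour} of \(f\) if it has a run that meets the run of \(f\).
    By Lemma~\ref{lem:sc}(i), neither of these runs contains the other.
    So the run of \(f'\) contains an endpoint of the run of \(f\), and extends beyond it by more than \(2\lambda\ell(f')\).
    Two neighbours at the same endpoint would overlap by more than Lemma~\ref{lem:sc}(i) allows, so \(f\) has at most two neighbours.
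    The wires of \(f\) that contain an edge of a neighbour therefore have total length less than \(2\lambda\ell(f)\).
    By Lemma~\ref{lem:count}, there is a wire \(\omega\) of \(f\) that has nonzero signed count along \(p\) and contains no edge of a neighbour.

    We claim that the wall of \(\omega\) is isolated.
    Let \(e\) be an edge of \(p\) in \(\omega\), and suppose that \(e'\) is an edge of \(p\) that lies in the same wall but not in \(\omega\).
    Consider the reduced path \(e = e_0, \omega_1, \dots, \omega_n, e_n = e'\) in \(\mathcal{I}\), and let \(f_i\) be the polygon of \(\omega_i\).
    By Lemma~\ref{lem:gallery}(iii), each \(f_i\) has a run, and the runs of \(f_i\) and \(f_{i+1}\) meet.
    If \(\omega_1 \neq \omega\), then \(f_1\) is a neighbour of \(f\) containing \(e_0 \in \omega\).
    If \(\omega_1 = \omega\), then \(n \geq 2\) and \(f_2\) is a neighbour of \(f\) containing \(e_1 \in \omega\).
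    Either case contradicts the choice of \(\omega\), proving the claim.

    The wall associated to a run meets \(p\) only in edges that lie in this run and in no other.
    The walls we have found are therefore distinct.
    Runs and edges have length at most \(L\), so there are at least \(\ell(p)/L\) of them.
\end{proof}

\section{Reduction to finitely many directions}
\label{sec:finite}

There are infinitely many walls in general, so in a finite dimensional space some of them must share a direction.
We use separability to ensure that this happens only for walls that are far apart.

\begin{lemma}
\label{lem:directions}
    For any \(R \geq L\) there are a finite dimensional Euclidean space \(E\), an orthogonal representation \(\pi\) of \(\Gamma\) on \(E\), and a unit vector \(n_e \in E\) for each oriented edge \(e\), such that the following hold:
    \begin{enumerate}[label=(\roman*)]
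        \item \(n_e\) depends only on the oriented wall of \(e\), and \(n_{e^{-1}} = -n_e\);
        \item \(n_{ge} = \pi(g)n_e\) for all \(g \in \Gamma\);
        \item if \(e\) and \(e'\) lie in distinct walls and are at distance at most \(R\), then \(\langle n_e, n_{e'} \rangle = 0\).
    \end{enumerate}
\end{lemma}

\begin{proof}
    Call two distinct oriented walls \emph{close} if they contain edges at distance at most \(R\).
    There are finitely many \(\Gamma\)-orbits of close pairs.
    For each representative pair of the form \((W,gW)\), the element \(g\) lies outside the stabiliser \(H\) of \(W\).
    By Lemma~\ref{lem:walls}, there is a finite index normal subgroup \(\Gamma' \lhd \Gamma\) such that \(g \notin \Gamma' H\) in each of these finitely many cases.
    As \(\Gamma'\) is normal, no two close oriented walls lie in the same \(\Gamma'\)-orbit.
    In particular, no element of \(\Gamma'\) reverses a wall.

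    Choose a \(\Gamma'\)-invariant orientation on each of the finitely many \(\Gamma'\)-orbits of walls, and let \(E\) have these orbits as an orthonormal basis.
    Let \(n_e\) be the basis vector of the wall of \(e\), with the sign given by the orientation of \(e\).
    The action of \(\Gamma\) on oriented walls induces an action \(\pi\) on \(E\) by signed permutations, and (i)--(iii) follow.
\end{proof}

Fix \(R \geq L\) and data as in Lemma~\ref{lem:directions}.
For an edge path \(p = e_1 \dots e_r\), consider the product
\[
    B(t_{e_1}n_{e_1}) \cdots B(t_{e_r}n_{e_r}).
\]
It is trivial when \(p = ee^{-1}\).
It is also trivial when \(p\) is a polygon: the wires of \(p\) receive orthonormal vectors by Lemmas~\ref{lem:walls} and \ref{lem:directions}, so Lemma~\ref{lem:flat} applies.
The product therefore depends only on the endpoints of \(p\), and we denote it by \(T(p_-,p_+)\).
Lemma~\ref{lem:directions}(ii) gives \(T(gx,gy) = \pi(g)T(x,y)\pi(g)^{-1}\) for all \(g \in \Gamma\) and vertices \(x, y\).
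Hence the formulae
\begin{equation}
\label{eq:rho}
    \rho(g) = T(1,g)\pi(g) \quad \textrm{and} \quad \phi(x) = T(1,x)o
\end{equation}
define a homomorphism \(\rho \colon \Gamma \to \Isom(\HH(E))\) and a \(\rho\)-equivariant map on the vertices of \(X\).
We extend \(\phi\) over each edge \(e\) by mapping it at constant speed onto a geodesic segment, which has length \(t_e\).

\begin{proposition}
\label{prop:growth}
    There is a constant \(a > 0\), independent of \(R\) and of the choices in Lemma~\ref{lem:directions}, such that every geodesic edge path \(p\) with \(\ell(p) \leq R\) satisfies
    \[
        d(\phi(p_-),\phi(p_+)) \geq a\,\ell(p).
    \]
\end{proposition}

\begin{proof}
    We use the following constants:
    \begin{itemize}
        \item \(t_0 > 0\) is the least of the finitely many values taken by \(t_e\);
        \item \(b = \frac{1}{4}\sinh^2 t_0\) and \(a = \log(1+b)/(2L)\).
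    \end{itemize}
    Let \(p = e_1 \dots e_r\) have vertices \(x_0, \dots, x_r\), and set
    \[
        v_j = T(x_j,x_0)o, \qquad h_j = -\langle v_j,o \rangle = \cosh d(\phi(x_0),\phi(x_j)).
    \]
    Then \(v_0 = o\) and \(v_j = B(-t_{e_j}n_{e_j})v_{j-1}\), and the triangle inequality gives \(|\log(h_j/h_{j-1})| \leq t_{e_j}\).

    Orient each wall \(W\) crossed by \(p\) and write \(n_W\) for its vector.
    These vectors are orthonormal, since \(\ell(p) \leq R\).
    By \eqref{eq:boost}, the coordinate \(\langle v_j,n_W \rangle\) changes only when \(e_j\) lies in \(W\).
    In that case, if \(n_{e_j} = \delta n_W\) and \(t\) is the common value of \(t_e\) on \(W\), we have
    \begin{equation}
    \label{eq:recursion}
        \langle v_j,n_W \rangle = (\cosh t)\langle v_{j-1},n_W \rangle - \delta(\sinh t)h_{j-1}.
    \end{equation}

    Suppose that \(W\) is isolated, and that \(p\) crosses it at the times \(j_1 < \dots < j_k\) with signs \(\delta_1, \dots, \delta_k\).
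    Then \(k \leq 24\) and \(\sum \delta_i\) is a nonzero integer.
    For \(j \geq j_k\), equation \eqref{eq:recursion} gives
    \[
        \langle v_j,n_W \rangle = -(\sinh t) \sum_{i=1}^k \delta_i (\cosh t)^{k-i} h_{j_i-1}.
    \]
    By convexity of polygons, the subpath \(e_{j_1} \dots e_{j_k}\) is a single edge or lies in a polygon, so the numbers \(t_e\) along it sum to at most \(1/100\).
    Each term \((\cosh t)^{k-i}h_{j_i-1}\) thus differs from \(h_{j_k}\) by at most \((e^{1/50}-1)h_{j_k}\).
    Since \(24(e^{1/50}-1) < 1/2\), we obtain
    \begin{equation}
    \label{eq:isolated}
        \langle v_j,n_W \rangle^2 \geq b\,h_{j_k}^2 \quad \textrm{for all } j \geq j_k.
    \end{equation}

    Let \(i_1 < \dots < i_l\) be the times at which the isolated walls are crossed for the last time, and for \(0 \leq k \leq l\) put
    \[
        S_k = 1 + b(h_{i_1}^2 + \dots + h_{i_k}^2).
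    \]
    As \(v_j\) lies on the hyperboloid, \(h_j^2 = 1 + \sum_W \langle v_j,n_W \rangle^2\).
    So \eqref{eq:isolated} implies that \(h_{i_{k+1}}^2 \geq S_k\) for \(k < l\), and that \(h_r^2 \geq S_l\).
    The first inequality gives \(S_{k+1} \geq (1+b)S_k\).
    Combining this with the second and with Proposition~\ref{prop:isolated},
    \[
        d(\phi(p_-),\phi(p_+)) \geq \log h_r \geq \tfrac{l}{2}\log(1+b) \geq a\,\ell(p). \qedhere
    \]
\end{proof}

\section{Proofs of main results}
\label{sec:end}

\begin{proof}[Proof of Theorem~\ref{thm:main_better}]
    Adopt Convention~\ref{conv} and apply Procedure~\ref{proc}.
    We choose constants in the following order:
    \begin{itemize}
        \item \(a_1\) and \(a_2\) are the least and greatest values of \(t_e/\ell(e)\), and \(a\) is the constant of Proposition~\ref{prop:growth};
        \item \(A = \max\{1, a_2/a\}\), and \(R_0, A', c'\) are given by Lemma~\ref{lem:local_global} with \(c = A\);
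        \item \(R = \max\{L, R_0/a_1 + 2\}\).
    \end{itemize}
    Let \(E\) be given by Lemma~\ref{lem:directions} for this \(R\), and let \(\rho\) and \(\phi\) be as in \eqref{eq:rho}.
    Every path \(p\) in \(X\) satisfies \(a_1\ell(p) \leq \ell(\phi(p)) \leq a_2\ell(p)\).

    Let \(p\) be a geodesic edge path, and let \(q\) be a subpath of \(\phi(p)\) of length at most \(R_0\).
    Extending \(q\) by at most \(1/100\) at each end, we obtain a path \(\phi(p')\), where \(p'\) is an edge subpath of \(p\) of length at most \(R\).
    By Proposition~\ref{prop:growth},
    \[
        \ell(q) \leq a_2\ell(p') \leq A\,d(\phi(p'_-),\phi(p'_+)) \leq A\,d(q_-,q_+) + A.
    \]
    Lemma~\ref{lem:local_global} now shows that \(\phi(p)\) is \((A',c')\)-quasigeodesic, so
    \[
        a_1\ell(p) \leq A'\,d(\phi(p_-),\phi(p_+)) + c'.
    \]
    As \(\phi\) is also Lipschitz, it is a quasi-isometric embedding of \(X\) in \(\HH(E) = \HH^N\), where \(N = \dim E\).
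    By \eqref{eq:epsilon}, it sends each original edge of the Cayley graph to a path of length at most \(\eta\).

    Since \(\Gamma\) acts properly and cocompactly on \(X\), the orbit maps of \(\rho\) are quasi-isometric embeddings.
    Thus \(\rho(\Gamma)\) is discrete and convex cocompact.
    The kernel of \(\rho\) is finite, and so it is trivial because \(\Gamma\) is torsion-free.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
    By Theorem~\ref{thm:qcerf}, \(G\) has a torsion-free subgroup \(\Gamma\) of finite index, and we take \(\Gamma = G\) if \(G\) is torsion-free.
    Now apply Theorem~\ref{thm:main_better}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:random}]
    With overwhelming probability, a random presentation at density \(d < \lambda/2\) satisfies \(C'(\lambda)\) and defines a torsion-free group; see \cite[Section 9.B]{Gromov} and \cite{Ollivier}.
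    Theorem~\ref{thm:main} applies when \(\lambda = 1/400\).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cat}]
    By Theorem~\ref{thm:main}, the group acts properly and cocompactly on a closed convex subset of some \(\HH^N\).
    Such a subset is a proper CAT(\(-1\)) space.
\end{proof}

\end{document}
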